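# The spectral dimension of random surfaces with central charge two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study planar random surfaces in $\mathbb R^2$ with the free field propagator as link factor. Their matter central charge is $c=2$, the first integer above the barrier at $c=1$. We prove that the susceptibility of surfaces without bridges diverges at the critical point. It follows that the surfaces are branched polymers when bridges are allowed: the entropy exponent is $1/2$, the scaling limit is the Brownian continuum random tree, and the spectral dimension is $4/3$. The proof uses no small parameter.

## 1 Introduction

Durhuus, Jonsson and Wheater [1] proved that generic random trees have spectral dimension $d_s=4/3$, where $d_s$ is defined by the decay $t^{-d_s/2}$ of the return probability of simple random walk. They left open the case of graphs with loops, above all the random surfaces of quantum gravity. For the uniform infinite triangulation, a surface without matter, $d_s=2$ [2].

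A random surface in $\mathbb R^D$ carries $D$ free fields and has central charge $c=D$ [3]. The scaling relations of Liouville theory [4] have no real solution for $c>1$, and such surfaces have been expected since the 1980s to degenerate into trees, or *branched polymers*; see [5, 6]. We prove this for $D=2$.

A *cubic map* is a connected planar map with all vertices of order three, the dual of a triangulation. We allow multiple edges, but no edge from a vertex to itself. Place the vertices in $\mathbb R^2$, and give an edge with displacement $y$ the factor $\int_0^\infty \ell^{-1}e^{-\ell-\pi|y|^2/\ell}d\ell$, the propagator of a free massive field. Integrating over all positions but one gives the finite weight
$$A(G)=\int\frac{e^{-|\ell|}\,d\ell}{U_G(\ell)},\qquad U_G(\ell)=\sum_{\mathcal T}\prod_{e\notin\mathcal T}\ell_e,\qquad |\ell|=\sum_e\ell_e, \tag{1}$$
where $\mathcal T$ runs over spanning trees. Thus $A$ is an inverse Laplacian determinant averaged over edge resistances $\ell_e>0$. If $G$ has $2n$ vertices, homogeneity shows that $|\ell|$ has the Gamma$(2n-1)$ law under this measure.

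Let $Z_n$ be the total weight of rooted bridgeless cubic maps with $2n$ vertices. Let $g_c$ be the radius of convergence of the *susceptibility* $\chi(g)=\sum_n nZ_ng^{2n}$.

**Theorem 1.** *We have $0<g_c<\infty$ and $\chi(g_c)=\infty$.*

Now allow bridges, and consider maps with a root $r$ of order one and an odd number $N$ of vertices of order three. Let $\widetilde Z_N$ be their total weight, and choose $G_N$ with probability $A(G)/\widetilde Z_N$.

**Theorem 2.**

*(a) $\widetilde Z_N\sim Cg_0^{-N}N^{-3/2}$ for some $C,g_0>0$.*

*(b) With graph distances divided by a constant times $\sqrt N$ and the uniform measure on vertices, $G_N$ converges in distribution to the Brownian continuum random tree in the Gromov–Hausdorff–Prokhorov topology.*

*(c) $G_N$ converges locally to an infinite map. Almost surely its ball of radius $R$ has $R^{2+o(1)}$ vertices and its return probabilities are $p_{2n}(r,r)=n^{-2/3+o(1)}$. So $d_s=4/3$.*

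The same model with $D=1$ was solved by Kazakov and Migdal [7] and is not a branched polymer. The case $D=2$ was studied numerically by Dalley and Klebanov [8]. That a divergent susceptibility leads to trees is an idea of Durhuus, Fröhlich and Jonsson [9]. Tree limits are known for Fortuin–Kasteleyn maps with $q>4$ [10], which have an exact encoding. We know of no published proof for surfaces carrying free fields.

Our proof develops a physical argument of Kutasov and Seiberg [11]: a string with gapless modes has so many states that the annulus amplitude diverges. We use the light-cone form of Feynman graphs [12], Mandelstam's diagrams [13], and the tilings of Brooks, Smith, Stone and Tutte [14]; a related Jacobian appears in [15]. The entropy bounds follow the method of Donsker and Varadhan.

In Section 2 we represent surfaces as histories of a string. Assuming that the susceptibility is finite, we bound the energy of the string from below in Sections 3 and 4. Section 5 derives contradictory bounds on $Z_n$ and so proves Theorem 1. Theorem 2 is proved in Section 6, and Section 7 contains some remarks. One technical lemma is left to an appendix.

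## 2 Surfaces as histories of a string

**Lemma 1.** *On a connected graph with resistances $\ell_e$, prescribe external currents at the vertices and electromotive forces around the cycles. Let $x_e$ be the resulting currents, $y$ the loop currents, and $t$ the potentials relative to one vertex. Where no $x_e$ vanishes, $\ell\mapsto(y,t)$ is injective and*
$$\frac{d\ell}{U(\ell)}=\frac{dy\,dt}{\prod_e|x_e|}.$$

*Proof.* The voltage drop $h_e$ is affine in $t$, the current $x_e$ is affine in $y$, and $\ell_e=h_e/x_e$. Hence $x_e\,d\ell_e=dh_e-\ell_e\,dx_e$. Let $\Gamma$ be the matrix of fundamental cycles of a spanning tree. Replace these forms by those of the tree edges together with the image of all of them under $\Gamma$. This change is unimodular. Since $\Gamma dh=0$, the Jacobian matrix becomes block triangular. One block is unimodular and the other is $-\Gamma\,\mathrm{diag}(\ell)\Gamma^T$, with determinant $\pm U$. ∎

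A *configuration* of a string of length $L$ is a finite set $a\subset(0,L)$. We use Lebesgue measure $da$, with unit mass on the empty set. The points of $a$ are called *faces*. The intervals between them are called *partons* and have widths $x_i$.

At a *vertex*, a new face $\sigma$ splits a parton of width $x$ into widths $x_1,x_2$, or the reverse merging occurs. Put $\kappa=(x_1x_2x)^{-1/2}$ and $x_-=\min(x_1,x_2)$. For $\psi\ge0$ in $L^2(da)$ and a function $w$ of the vertex, define the *flux*
$$J[w]=\int\psi(a)\,\psi(a\cup\{\sigma\})\,\kappa\,w\;da\,d\sigma .$$
Write $\langle Q\rangle=\langle\psi,Q\psi\rangle$, and define
$$H=H_0-gV,\qquad H_0=\sum_i\frac1{x_i},\qquad \langle V\rangle=2J[1].$$
Dilating the string by $\lambda$ divides $H$ by $\lambda$. For any function $\beta(x_1,x_2)$ that is positive where $w\neq0$,
$$2J[w]\le\Big\langle\sum_{\rm partons}\int_0^x\frac{w^2\kappa^2}{\beta}\,dx_1\Big\rangle+\Big\langle\sum_{\rm faces}\beta\Big\rangle. \tag{2}$$
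The choice $\beta=1/x_1+1/x_2$ gives $V\le3H_0$. Let $g_*<\infty$ be the largest $g$ for which $H\ge0$. It does not depend on $L$.

A *history* $\omega$ is a trajectory from $a$ to $b$ with finitely many vertices in a time interval $[0,T]$. Its *size* is $|\omega|=\int H_0\,dt$, and its weight is
$$W(d\omega)=da\;e^{-|\omega|}\prod_{\rm vertices}g\kappa\,dt\prod_{\rm splittings}d\sigma .$$
This is the kernel of $e^{-TH}$. We use the following standard fact. *If $Q(a)\le H_0/2$ and $H-Q\ge0$ on functions supported in $\Omega$, then the kernel $e^{\int Q\,dt}W$, restricted to histories in $\Omega$, has norm at most one.* For smaller $g$ this follows from the convergent Neumann series for the resolvent, and the general case follows by monotone convergence.

Each parton sweeps out a rectangle of width $x_e$ and height $h_e$. Regarding the rectangles as edges gives a planar cubic network with resistances $\ell_e=h_e/x_e$. Time is the potential, and the positions of the faces are loop currents. Each edge carries the factor $e^{-\ell_e}/x_e$. By Lemma 1, $W$ is therefore the measure in (1), with a factor $g$ for each vertex. This is where $D=2$ enters. Conversely, a planar cubic network with two terminals on the outer face and no vanishing current comes from a history [14].

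**Lemma 2.** $1/3\le g_*\le g_c$.

*Proof.* If $g<g_*$, the histories of all durations from one parton to one parton have finite total weight. Cut the root edge $e$ of a bridgeless cubic map $G$, and pass a unit current between its halves. Every edge lies on a simple path between them, so for almost all $\ell$ no current vanishes. Hence $\sum g^{2n}A(G\setminus e)<\infty$. Since $U_G\ge\ell_eU_{G\setminus e}$, we have $\sum_eA(G\setminus e)\ge(2n-1)A(G)$. Thus $\sum Z_ng^{2n}<\infty$. ∎

To prove Theorem 1 it now suffices to show that $\chi(g_*)=\infty$. **Until the end of Section 5.1 we set $g=g_*$ and assume $\chi(g_*)<\infty$.** The letters $c,C$ denote positive constants.

A face is *persistent* if it is present throughout a history. A history without persistent faces is *connected*. The persistent faces cut any history into connected *components* $\omega_i$, of widths $L_i$. The weight of connected histories has a density with respect to $da\,db$.

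**Lemma 3.** *There is an increasing function $F$, with $0\le F(y)\le y$ and $F(y)\to\infty$, with the following property. Let $\mathcal Z(L/T)$ be the squared Hilbert–Schmidt norm of the kernel $e^{F(|\omega|)}W$ restricted to connected histories. Then $\mathcal Z\le1+\mathcal Z_1$, where $\int_0^\infty\mathcal Z_1(s)\,ds/s<\infty$.*

*Proof.* By scaling, the norm depends only on $L/T$. Squaring the kernel and integrating glues one connected history to the reversal of another, giving a history of period $2T$. The history without vertices contributes at most $1$. Let $\mathcal Z_1$ be the contribution of the others.

No face goes around the time circle, so the graph is connected. Every edge lies on a cycle of current. We thus get a bridgeless cubic map with two marked faces, the sides of the string. It is driven by the electromotive force $2T$, and $L$ is a loop current. By Lemma 1, the weight of these histories, integrated against $dL$, is at most $2T$ times that of the marked maps. The factor $2T$ comes from the origin of time.

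The resistances around the left face add up to at least $2T/L$. So the sum of $2T/L$ over pairs of faces is at most $2(n+2)|\ell|$. Each map has $6n$ rootings, and therefore
$$\int_0^\infty\mathcal Z_1(s)\frac{ds}s\le\sum_n\frac{n+2}{3n}Z_ng^{2n}\,\mathbb E\big[\Gamma_ne^{2F(\Gamma_n)}\big],$$
where $\Gamma_n$ has the Gamma$(2n-1)$ law. This is finite for $F=0$, hence also for some $F$ that grows slowly enough. ∎

## 3 Cutting a history into components

A *state* is a function $\psi\ge0$ with $\|\psi\|=1$ and $\langle H_0\rangle<\infty$. Its *energy* is $E=\langle H\rangle$. Replacing a function by its absolute value does not raise the energy, so lower bounds on $H$ need only be checked on states.

Each state defines a stationary reversible process with law $\psi^2da$, which jumps from $a$ to $b$ at rate $g\kappa\,\psi(b)/\psi(a)$. Let $q(a)$ be the total jump rate. Its mean $2gJ[1]$ is finite. The law of a history has density $\psi(a)\psi(b)\exp\int(H_0-q)dt$ with respect to $W$, and the mean of $H_0-q$ is $E$. By Jensen's inequality,
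$$\int\Xi\,\psi(a)\psi(b)\,dW\le1\quad\Longrightarrow\quad\mathbb E\log\Xi\le TE. \tag{3}$$

A *code* assigns to each $a$ a probability distribution $p(\cdot|a)$ on the subsets of its faces. Suppose a rule selects from each history a set $S$ of persistent faces, and put
$$\mathrm{cost}(S)=-\tfrac12\,\mathbb E\log\big[p(S|a)\,p(S|b)\big].$$
The set $S$ cuts the string into windows. Let $\Xi_i$ be a function of the history in window $i$, such that the kernel $\Xi_iW$ has norm at most one. Then
$$\mathbb E\sum_i\log\Xi_i\le TE+\mathrm{cost}(S). \tag{4}$$
Indeed, $\psi_S=\psi\,p(S|\cdot)^{1/2}$ lies in the tensor product of the spaces of the windows, and $\int\|\psi_S\|^2dS=1$. So (3) applies to $[p(S|a)p(S|b)]^{1/2}\prod\Xi_i$. The same argument works when $S$ is a union of two separately coded sets, on both of which the $\Xi_i$ may depend.

Let $\rho(t)$ be the mean number of faces that persist during $[0,t]$. The next lemma is proved in the appendix.

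**Lemma 4.** *Given $\psi$, $T_0>0$ and $\varepsilon\in(0,1]$, there is a code with the following property. Consider any second reversible process with law $\psi^2da$, whose jump rates are within constant factors of those of the first. Suppose both processes satisfy $\rho(t)\le MT_0/t$ for $t\le T_0$, where $M\ge1$. If $T\in[T_0/2,T_0]$, every random set $S$ of faces persistent for the second process satisfies*
$$\mathrm{cost}(S)\le C\log(2/\varepsilon)\,\mathbb E|S|+C\varepsilon M .$$
*The set $S$ may include the ends of the string.*

Write $\mathrm{Av}$ for the average over $T\in[T_0/2,T_0]$. As $T$ increases, components can only merge. The mean number of distinct intervals occupied by components in this range is therefore at most $2(1+\rho(T_0/2))$. By Lemma 3,
$$\mathrm{Av}\,\mathbb E\sum_i\log\mathcal Z(L_i/T)\le C\big(1+\rho(T_0/2)\big). \tag{5}$$

**Lemma 5.** *Let $M=1+L/T_0+T_0E$. Then $\rho(t)\le CMT_0/t$ for $t\le T_0$, and*
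$$\mathrm{Av}\,\mathbb E\sum_iF(|\omega_i|)\le CM .$$

*Proof.* Put $\Lambda=\sup_{t\le T_0}t\rho(t)$, which is finite. Use (4) with all persistent faces, and with $\Xi_i=e^{F(|\omega_i|)}\mathcal Z(L_i/T)^{-1/2}$ on connected histories and zero otherwise. Apply Lemma 4 with $\varepsilon=1$ and (5), both with any $t\le T_0$ in place of $T_0$. Averaging over $T\in[t/2,t]$ gives
$$\mathrm{Av}\,\mathbb E\sum_iF(|\omega_i|)\le C(1+\Lambda/t+tE). \tag{6}$$

Choose $t$ with $t\rho(t)\ge\Lambda/2$. The mean number of components is at least $\Lambda/2t$, and at most $\Lambda/4t$ of them are wider than $4Lt/\Lambda$. The others have size at least $T/L_i\ge\Lambda/8L$. So the left side of (6) is at least $(\Lambda/4t)F(\Lambda/8L)$. Since $F\to\infty$, either $\Lambda\le CL$ or $\Lambda\le C(t+t^2E)$. Hence $\Lambda\le CMT_0$, and (6) with $t=T_0$ finishes the proof. ∎

For $L=1$ the lemma gives $F(T_0/2)\le C(1+1/T_0+T_0E)$. Taking $T_0$ large and rescaling, we obtain, for some $m_0\in(0,1/2]$,
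$$H\ge m_0/L. \tag{7}$$

## 4 Lower bounds on the energy

Let $N_\theta$ be the number of partons of width at least $\theta$. Call a configuration *narrow* if all its partons have width at most $1$.

**Lemma 6.** *For every state, $J[1_{x\ge4\theta}]\le C(E+\theta^{-1}\langle N_{\theta/2}\rangle)$. For states on narrow configurations, $J[x^2]\le C(E+L)$.*

*Proof.* Take a grid of intervals of length $\theta$ with a uniformly random offset. Call an interval *empty* if it lies inside a parton, and shrink every empty interval to a quarter of its length. For a fixed pattern of empty intervals this translates the faces. It turns the restriction of $\psi$ to that pattern into a function $\psi'$ on a shorter string.

Shrinking increases $H_0$ by at most $3N_\theta/\theta$. At a vertex that preserves the pattern it does not decrease $\kappa$. If $x\ge4\theta$, it reduces $x$ to at most $5x/8$, and so multiplies $\kappa$ by at least $5/4$.

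A given vertex changes the pattern with probability at most $w=(x_-/\theta)^{1/2}1_{x\ge\theta}$. By (2) with $\beta=\theta^{-1}1_{x\ge\theta}$, we have $J[w]\le C\theta^{-1}\langle N_{\theta/2}\rangle$. Summing over patterns and averaging over the offset gives
$$\mathbb E\sum\langle\psi',H\psi'\rangle\le E+C\theta^{-1}\langle N_{\theta/2}\rangle-\tfrac g2J[1_{x\ge4\theta}]. \tag{8}$$
The left side is nonnegative, which proves the first claim. For the second, multiply by $\theta^2$ and sum over dyadic $\theta\le1$. ∎

The next lemma is the central step. If a long string had almost no energy, slow dilations would produce more states than Lemma 3 allows.

**Lemma 7.** *$H\ge cL$ on narrow configurations.*

*Proof.* By (7) we need only consider large $L$. Fix a large $R$, then a large $T_0$, and put $\lambda=RT_0$. Suppose that $L$ is large and that a state on narrow configurations has $E\le L/\lambda^2$.

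*Deforming the state.* Choose smooth diffeomorphisms $f_0,f_1,f_2$ of $[-10,10]$, equal to the identity near the ends, such that
$$f_0(u)=u,\qquad f_1(u)=u-1\ \text{ on }[0,5],\qquad f_2(u)=u/2\ \text{ on }[-1,5].$$
Divide the line into blocks of length $20\lambda$ with a uniformly random offset. On block $j$ apply the rescaled map $f_{\varphi_j}$, where the $\varphi_j$ are independent and uniform on $\{0,1,2\}$. Call the resulting map $f$. Let $\psi^\varphi$ be the state whose square is the image of $\psi^2da$, and write $a^0=f^{-1}(a)$.

A bar will denote the mean of $f'$ over a parton. The deformation multiplies a term of $H_0$ by $1/\bar f$. It multiplies the flux at a vertex by $(f'(\sigma)/\bar f_1\bar f_2\bar f)^{1/2}$, where the three means are over the partons of widths $x_1,x_2,x$. Each factor has the form
$$1/f'+s\,(1/f')'+O(x^2/\lambda^2),$$
evaluated at a point of the parton, with $s$ independent of $f$. Because of the random offset, $1/f'$ has constant mean and its derivative has mean zero. By Lemma 6, the energy $E^\varphi$ of $\psi^\varphi$ satisfies
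$$\mathbb E\,E^\varphi\le CE+C(L+J[x^2])/\lambda^2\le CL/\lambda^2 . \tag{9}$$

The factors are also bounded above and below. So the process of $\psi^\varphi$, pulled back by $f$, is a second process as in Lemma 4. Its partons have bounded width, so all components have size at least $cT$. Let $S$ be the set of all its persistent faces. Lemma 5, used at $T_0/2$, gives $\mathbb E|S|\le\rho(T_0/2)\le CL/(T_0F(cT_0))$ on average over $\varphi$. By Lemma 4 and (5), the averages of
$$\mathbb E|S|,\qquad \mathrm{cost}(S^0),\qquad \mathbb E\sum_i\log\mathcal Z(L_i/T) \tag{10}$$
are bounded above by $o(L/T_0)$ as $T_0\to\infty$. The code here depends on $\psi$ but not on $\varphi$.

*Detecting the deformation.* Let $\tau(u)=\max(0,1-|u-1|)$. In a block lying inside the string, let $x(u)$ be the width of the parton at rescaled position $u$. Define
$$y_i(a)=\int\tau(u-i)\log x(u)\,du,\qquad Y=(y_0,y_1).$$
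We have $\tau(u/2)=\frac12\tau(u)+\tau(u-1)+\frac12\tau(u-2)$. In terms of $y_i=y_i(a^0)$, the three possible deformations therefore give
$$Y=(y_0,y_1),\qquad Y=(y_1,y_2),\qquad Y=\big(\tfrac14(y_0+2y_1+y_2)-\log2,\ \ast\big).$$
If the first two are at distance $d$ in the maximum norm, the third is at distance at least $\log2-d$ from the first. So no ball of radius $1/6$ contains all three.

Put $q_j(i|a^0,b)=2/5$ if the $i$-th of these values is within $1/6$ of $Y(b)$ in block $j$, and $1/15$ otherwise. Then $\sum_iq_j(i|a^0,b)\le1$.

A vertex changes $Y$ by at most $x/\lambda$. For a stationary reversible process, the mean square increment in time $T$ is at most $T$ times the mean rate of squared jumps. By Lemma 6, the mean number of blocks with $|Y(b)-Y(a)|>1/6$ is at most $CT_0L/\lambda^2$. In every other block, $3q_j(\varphi_j|a^0,b)=6/5$.

*Counting.* Condition on the offset and on $\varphi_j$ for the two blocks containing the ends of the string. Call a block inside the string *free* if it does not meet $S$. Set
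$$\Xi=\Big[p(S^0|a^0)\,p(S^0|b^0)\prod_{j\ \rm free}3q_j(\varphi_j|a^0,b)\Big]^{1/2}\prod_i\mathcal Z(L_i/T)^{-1/2}.$$
We claim that $\mathbb E_\varphi\int\Xi\,\psi^\varphi(a)\psi^\varphi(b)\,dW\le1$.

Fix $S$. The product of the connected kernels, normalized by the factors $\mathcal Z^{-1/2}$, has norm at most one in $L^2(da\,db)$. Here $da$ and $db$ integrate over the faces outside $S$. Applying Cauchy–Schwarz in $(a,b)$ and then in $\varphi$ bounds the square of the contribution of $S$ by
$$\int da\,db\;\mathbb E_\varphi\Big[\psi^\varphi(a)^2p(S^0|a^0)\prod_{j\ \rm free}3q_j\Big]\;\mathbb E_\varphi\big[\psi^\varphi(b)^2p(S^0|b^0)\big].$$
In the first factor, change variables from $a$ to $a^0$. Neither $S^0$ nor the remaining Jacobian depends on the free $\varphi_j$. Averaging over these replaces the product of the $3q_j$ by at most $1$. The expression is thus at most $\Pi(S)^2$, where $\Pi(S)=\mathbb E_\varphi\int\psi^\varphi(a)^2p(S^0|a^0)\,da$. Since $\int\Pi(S)\,dS=1$, the claim follows.

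As in (3), $\mathbb E\log\Xi\le T\,\mathbb E E^\varphi$. There are at least $L/20\lambda-2$ blocks inside the string. Averaging over $T$ and using (9) and (10), we obtain
$$\frac12\log\frac65\cdot\Big(\frac L{20RT_0}-2\Big)\le\frac{CL}{R^2T_0}+o\Big(\frac L{T_0}\Big).$$
This is false when $R$, then $T_0$, and then $L$ are large. ∎

**Lemma 8.** *For $L\le3$, we have $H\ge c\,\mathcal D$, where $\mathcal D=\sum_ix_i^{-7/8}$.*

*Proof.* Put $\Theta_\delta=\sum_{x_i\ge\delta}1/x_i$. Let $\eta(\delta)$ be the largest number such that $H\ge\eta\,\Theta_\delta$ on narrow configurations of every length. It is nondecreasing in $\delta$, and positive by Lemma 7.

Let $1+\beta=2^{1/16}$. It suffices to prove that $\eta(2\delta)\le(1+\beta)\eta(\delta)$ for all small dyadic $\delta$. For then $\eta(\delta)\ge c\delta^{1/16}$. Averaging the inequalities $H\ge\eta(\delta)\Theta_\delta$ with weights proportional to $\delta^{1/16}$ gives the lemma for $L\le1$, and scaling gives the rest.

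Suppose the inequality fails along a sequence $\delta\to0$. Then $\eta=\eta(\delta)\to0$. Write $\Theta=\Theta_\delta$. By scaling, $H\ge(1+\beta)\eta\Theta$ on configurations with all widths at most $1/2$. The shrinking in Lemma 6 with $\theta=1/16$ makes all widths smaller than $1/2$, and does not decrease $\Theta$ when $\delta\le1/64$. So (8) yields
$$H\ge(1+\beta)\eta\Theta-CN_{1/32}\quad\text{on narrow configurations.} \tag{11}$$

Fix a small $T_0<\beta/2$. Choose $L$ and a state on narrow configurations with $E\le(1+T_0)\eta\langle\Theta\rangle$. By (11) and Lemma 7,
$$L\ge1/32,\qquad cL\le\eta\langle\Theta\rangle\le E\le CL .$$
So $M\le CL/T_0$ in Lemma 5. Below, $o(\cdot)$ refers to $\delta\to0$ with $T_0$ fixed.

Call a component *heavy* if its size exceeds $\eta^{-1/2}$. By Lemma 5, for some $T\in[T_0/2,T_0]$ the mean number of heavy components is $o(L)$. Code their left and right boundaries as two sets. By Lemma 4 this costs $o(L)$.

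Apply (4), with $\Xi_i=\exp\int\big((1+\beta)\eta\Theta-CN_{1/32}\big)dt$ in the heavy windows and $\Xi_i=\exp\int\eta\Theta\,dt$ in the others. These kernels have norm at most one, by (11) and the definition of $\eta$. We get
$$\beta\eta\,\mathbb E\int_{\rm heavy}\Theta\,dt\le T\big(E-\eta\langle\Theta\rangle\big)+C\,\mathbb E\int_{\rm heavy}N_{1/32}\,dt+o(L). \tag{12}$$

The other components contribute at most $C\eta^{1/2}M=o(L)$ to $\eta\,\mathbb E\int\Theta\,dt$. Hence the left side of (12) is at least $cT_0L-o(L)$.

The first term on the right is at most $CT_0^2L$. A parton of width at least $1/32$ that meets no vertex is a component by itself, and is not heavy. So the second term is at most $CT_0^2J[1_{x\ge1/32}]$, which is at most $CT_0^2L$ by Lemma 6. For small $T_0$ this contradicts (12). ∎

## 5 Proof of Theorem 1

### 5.1 Upper bound on $Z_n$

A *ring* is a finite set of faces on a circle. We define $H$ and $W$ as before, restricted to rings with at least two partons and to rotation invariant functions. Taking $\beta=\varepsilon(x_1^{-7/8}+x_2^{-7/8})$ in (2) gives
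$$J[x^s]\le\varepsilon\langle\mathcal D\rangle+C\varepsilon^{-1}\Big\langle\sum_ix_i^{2s-9/8}\Big\rangle. \tag{13}$$
In particular, $J[x^{1/8}]\le C\langle\mathcal D\rangle$.

Let $f=2g\kappa$ on rings with two partons, and $f=0$ elsewhere. This is the weight of merging the two partons into one. A history that begins and ends in this way is a circle or a bridgeless cubic map, with a marked source and sink of current. Write $H^{-1}$ for the kernel of histories of all durations. By Lemma 1,
$$\langle f,H^{-1}f\rangle\le C(1+\chi(g_*))<\infty. \tag{14}$$

**Lemma 9.** *On rings of circumference $1$, we have $H\ge c\,\mathcal D$.*

*Proof.* Open the ring at $0$ and lengthen each end by $1$. A state $\psi$ becomes a state $\hat\psi$ on a string of length $3$. Only the parton containing $0$ is affected. By rotation invariance, the energy of $\hat\psi$ is at most $E+2+2gJ[x]$, and its mean of $\mathcal D$ is at least $\langle\mathcal D-\sum x_i^{1/8}\rangle$.

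For $s>0$ and any $\varepsilon>0$ we have $\sum x_i^s\le\varepsilon^2\mathcal D+C_\varepsilon$. Lemma 8 and (13) therefore give
$$H\ge c\,\mathcal D-C. \tag{15}$$
It remains to show that $H\ge c$.

Put $f_1=\min(f,1)$. The function $e^{-H}f_1$ is positive everywhere, since every ring can merge down to two partons. By (14), $\langle f_1,e^{-tH}f_1\rangle$ is bounded in $t$. The same is then true for every function dominated by a multiple of $e^{-H}f_1$. These functions are dense, so $H\ge0$.

Suppose there are states $\psi_n$ with energies $E_n\to0$. For an event $\mathcal A$, put $w(\mathcal A)=\int_{\mathcal A}\psi_n(a)\psi_n(b)\,dW$. Since the total weight is at most one, (3) applied to $\frac12(1_{\mathcal A}/w(\mathcal A)+1_{\mathcal A^c})$ gives
$$\mathbb P(\mathcal A)\log\big(1/w(\mathcal A)\big)\le TE_n+\log2. \tag{16}$$

By (15), there is $C_1$ such that, with probability at least $7/8$, both $a$ and $b$ have at most $C_1$ faces. Cutting at a persistent face gives a string of length $1$. By (7), the histories with these endpoints and a persistent face have $w\le C_1e^{-m_0T}$. Fix a large $T$ with $\mathcal Z(3/T)<\infty$. By (16), the history is connected with probability at least $3/4$ for large $n$.

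Opening a history at $0$ decreases its weight by a factor at most $e^{2T+\Gamma}$. Here $\Gamma$ is the sum of $\log(2/x_0)$ over vertices whose parent parton contains $0$, and $x_0$ is the width of the child containing $0$. By rotation invariance, $\mathbb E\,\Gamma\le CTJ[x^{1/8}]\le CT$. So, with probability at least $1/2$, the history is connected and $\Gamma\le4CT$. By (16), this event has $w\ge c$.

It follows that $\langle\hat\psi_n,\mathcal C\hat\psi_n\rangle$ stays bounded away from zero, where $\mathcal C$ is the connected kernel of the string of length $3$. As $\mathcal C$ is Hilbert–Schmidt, a subsequence of $\psi_n$ has a nonzero weak limit $\psi\ge0$. Since $E_n\to0$, we have $e^{-tH}\psi=\psi$. Also $\langle f_1,\psi\rangle=\langle e^{-H}f_1,\psi\rangle>0$. This contradicts (14). ∎

**Lemma 10.** *For every $k$, we have $\sum_nn^kZ_ng_*^{2n}<\infty$.*

*Proof.* Attach $k+1$ legs to a bridgeless cubic map, at arbitrary points of its edges. Summing over their positions multiplies the weight by a constant times $|\ell|^{k+1}$. So it suffices to show that these decorated maps have finite total weight.

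Let current enter through the first leg, and let currents $P_1,\dots,P_k\in[1,2]$ leave through the others. For almost all $\ell$ and $P_i$, no edge current vanishes. We again use the potential as time.

At any time the visited part of the map is connected, since there is only one source. The edges entering a component of the unvisited part therefore form a minimal cut, that is, a cycle in the dual map. They define a ring of circumference $\sum_{i\in I}P_i$, where $I$ is the set of sinks in that component.

At a vertex with two incoming edges, two neighbouring partons merge. At a vertex with one incoming edge, a parton splits. The face between its children is either new or already a face $z$ of the ring. In the second case the ring divides in two, and no new loop current appears. A ring has a single parton only if that parton is a leg.

Let $\Psi_I(a)$ be the weight of all continuations of a ring $a$ with sinks $I$, integrated over the $P_i$ with their sum fixed. By Lemma 1 we obtain the following recursion, up to bounded factors from the legs. For a single sink, $\Psi_I=1$ on the ring with one parton and $\Psi_I=H^{-1}f$ elsewhere. For $|I|\ge2$, $\Psi_I$ is a sum over partitions $I=I'\cup I''$ of terms $H^{-1}\Sigma$, where
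$$\Sigma(a)=g\sum_{z\in a}\int d\sigma\,\kappa\,\Psi_{I'}(a')\Psi_{I''}(a'').$$
Here $a'$ and $a''$ are the arcs from $z$ to $\sigma$ and from $\sigma$ to $z$, each closed into a ring. All circumferences lie in $[1,2k]$, and constants may now depend on $k$.

Put $\mathcal B=\sum x_i^{1/8}$ and $\|\Psi\|_p^2=\int\Psi^2\,\mathcal D\,\mathcal B^p\,da$. We first prove a weighted bound of Agmon type:
$$\|H^{-1}\Sigma\|_p^2\le C_p\int\Sigma^2\,\mathcal B^p\,\mathcal D^{-1}\,da. \tag{17}$$
By monotone convergence we may take $g<g_*$, a bounded $\Sigma$, and the weight $v=\min(B_0+\mathcal B,B_1)^{p/2}$, with $B_1\to\infty$ at the end. Let $u=H^{-1}\Sigma$. A vertex changes $\log v$ by at most $px^{1/8}/B_0$. So $\langle v^2u,Hu\rangle$ differs from $\langle vu,Hvu\rangle$ by at most $C(p/B_0)^2J[x^{1/8}]$, with the flux computed for $vu$. For large $B_0$, (13) and Lemma 9 give $\langle v^2u,\Sigma\rangle\ge c\langle vu,\mathcal Dvu\rangle$. Now (17) follows by Cauchy–Schwarz.

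Since $f^2\le C/x_-$, (17) shows that $\|\Psi_I\|_p<\infty$ for a single sink and all $p$.

Next apply Cauchy–Schwarz to $\Sigma$. Give $z$ the weight $x_z^{1/8}$, where $x_z$ is the width of the parton following $z$. Give $\sigma$ the weight $x^{-7/8}(x/x_-)^{1/2}$. Each weight has total mass at most $C\mathcal B(a)$. Using $\mathcal D(a)\ge x^{-7/8}$, we find
$$\frac{\Sigma(a)^2}{\mathcal D(a)}\le C\,\mathcal B(a)^2\sum_z\int d\sigma\;y^{-1/8}(x_1x_2)^{-5/8}\,\Psi_{I'}(a')^2\,\Psi_{I''}(a'')^2 .$$
Here $y\le x_z$ and $x_1$ are the first and last partons of $a'$, and $x_2$ is the first parton of $a''$.

Integrating over $(a,z,\sigma)$ amounts to integrating over the circumference of $a'$ and over the two rings, each with one marked face. The sum of $y^{-1/8}(x_1x_2)^{-5/8}$ over the marked faces is at most $C\mathcal D(a')\mathcal D(a'')$. Also $\mathcal B(a)\le\mathcal B(a')+\mathcal B(a'')$. So (17) bounds $\|\Psi_I\|_p$ by products of norms $\|\Psi_{I'}\|_{p+2}\|\Psi_{I''}\|_{p+2}$.

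By induction, all these norms are finite, uniformly in the circumference. The total weight of the decorated maps is at most a constant times $\langle f,\Psi_{\{1,\dots,k\}}\rangle$, integrated over the circumference. This is finite because $\int f^2/\mathcal D<\infty$. ∎

### 5.2 Lower bound on $Z_n$

The next lemma does not use the assumption $\chi(g_*)<\infty$.

**Lemma 11.** *For all $N\ge2$, we have $\max_{N\le m<2N}Z_mg_*^{2m}\ge cN^{-12}$.*

*Proof.* Let $g_N$ be the largest $g$ for which $H\ge0$ on strings with at most $N$ partons. We first show that
$$g_N\le g_*\,\frac{N+1}{N-1}. \tag{18}$$
For integers $i,j$, consider configurations with $k$ partons where $k-i-j\le N$. Freeze the first $\max(i,0)$ and the last $\max(j,0)$ partons, and apply $g_NV\le H_0$ to those in between. On summing over $i,j\in\mathbb Z$, each parton is counted $N(N+1)/2$ times and each vertex $N(N-1)/2$ times. This proves (18).

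Now restrict to at most $N$ partons, and let $g<g_N$. A *cluster* is a connected piece of a history, lying between two faces or ends of the string that persist from its first vertex to its last. We require it to have at least $N$ and fewer than $2N$ vertices.

Every run of $N^2$ consecutive vertices contains a cluster. To see this, reveal the vertices in order. There are at most $N$ components, and each step adds one vertex and merges at most two components. The first component to reach $N$ vertices is a cluster.

Let $K=H_0^{-1/2}VH_0^{-1/2}$, and let $K^m_{\rm conn}$ be the part of $K^m$ given by connected sequences of vertices. Put
$$b_N=\sum_{m=N}^{2N-1}g_N^m\,\|K^m_{\rm conn}\|,$$
which is independent of the length of the string.

Take $h\ge0$ and $u=H^{-1}h$. Consider histories of all durations with boundary values $h$. Those with a marked cluster have weight at most $N^2b_N\langle u,H_0u\rangle$. Indeed, there are at most $N^2$ choices for its two sides. During the cluster the remaining parts evolve by a semigroup with nonnegative generator. By the spectral theorem we may replace that semigroup by a factor $e^{-sT}$ with $s\ge0$, which only decreases the kernel of the cluster.

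A history with $n$ vertices has at least $n/N^2-1$ clusters. Therefore
$$g\langle u,Vu\rangle\le N^2\langle h,u\rangle+N^4b_N\langle u,H_0u\rangle .$$
The left side equals $\langle u,H_0u\rangle-\langle h,u\rangle$. If $N^4b_N\le1/2$, it follows that $\|(1-gK)^{-1}\|\le2(N^2+1)$ on strings with at most $N$ partons. This is impossible as $g\uparrow g_N$. Hence $b_N>N^{-4}/2$.

Finally, $\|K^m_{\rm conn}\|^2_{\rm HS}$ is a sum over periodic histories with $2m$ vertices, one of them marked, with $L$ fixed and the period integrated. By scaling we may instead fix the period and integrate against $({\rm period}/L)\,dL$. The computation in Lemma 3 bounds the result by $Cm^2Z_m$. Together with (18), this gives $b_N\le CN^2\max_m(Z_mg_*^{2m})^{1/2}$. ∎

Lemmas 10 and 11 contradict each other. Hence $\chi(g_*)=\infty$, and Lemma 2 gives $g_c=g_*$. This proves Theorem 1. ∎

## 6 Proof of Theorem 2

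Cutting all bridges divides a map into *blobs*, and the weight $A$ factorizes over them. We regard the bridges as legs of the blobs. A blob is a single vertex with three legs, a cycle with legs, or a bridgeless cubic map with legs inserted along its edges.

Put $t(g)=\sum_N\widetilde Z_Ng^N$ and $z=2gt$. Inserting legs on either side of an edge of resistance $\ell$ multiplies its weight by $e^{z\ell}$. A cycle with $j+1$ vertices has weight $1/j$. Decomposing at the blob next to the root gives $t=\Phi(g,t)$, where
$$\Phi(g,t)=gt^2+g\log\frac1{1-z}+g\sum_{n\ge1}\frac{2n-1}{3n}\,Z_n\Big(\frac g{1-z}\Big)^{2n}.$$
For positive arguments, $\Phi$ is analytic when $g<g_c(1-z)$. By Theorem 1, $\partial_t\Phi$ is infinite outside this region.

Let $g_0$ be the radius of convergence of $t$. It is positive by the implicit function theorem, and finite because $g_c$ is. Since $t\ge gt^2$, the value $t_0=t(g_0)$ is finite. For $g<g_0$, the identity $t'=\partial_g\Phi+t'\partial_t\Phi$ gives $\partial_t\Phi<1$. Thus $\partial_t\Phi(g_0,t_0)\le1$, and *$\Phi$ is analytic at $(g_0,t_0)$*.

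We must have $\partial_t\Phi(g_0,t_0)=1$, for otherwise $t$ would be analytic at $g_0$. The series $t/g$ is an aperiodic series in $g^2$. The smooth implicit function theorem [16, Theorem VII.3] now gives a square-root singularity and proves (a).

Give a blob $\mathbf b$ with $|\mathbf b|$ vertices and $k$ outgoing legs the probability
$$\mu(\mathbf b)=g_0^{|\mathbf b|}\,t_0^{k-1}A(\mathbf b).$$
Then $k$ has mean one and positive variance, and $|\mathbf b|$ has an exponential moment. The map $G_N$ is a Galton–Watson tree of independent blobs, conditioned on total size $N$. By (a), this event has probability of order $N^{-3/2}$.

*Proof of (b).* Events of superpolynomially small probability remain negligible under the conditioning. Apply exponential concentration to the blobs in depth-first order. With high probability, all blobs have size at most $(\log N)^2$, their partial sums of sizes are linear up to $o(N)$, and the empirical law of $k$ converges together with its second moment.

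Along a line of descent, the many-to-one formula gives independent blobs with law $k\mu$, each with a uniformly chosen outgoing leg. Let $d>0$ be the mean distance gained in one such step. For every $\varepsilon>0$, with high probability, each blob of generation $j$ is at distance $jd$ from the root, up to an error $\varepsilon j+N^{1/4}$. Paths must pass through the bridges, so graph distances are approximated in the same way by $d$ times tree distances.

Given the multiset of blobs, the tree is uniform among plane trees with its degrees. Broutin and Marckert [17] prove the following for such trees with $n$ nodes. If the largest degree is $o(\sqrt n)$, and the offspring law converges with its second moment to a critical law of finite positive variance, then the height process divided by $\sqrt n$ converges to a multiple of the Brownian excursion. Together with the estimates above, this proves (b).

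*Proof of (c).* Fix the first generations of blobs, with $m$ legs leaving them. By the square-root singularity of $t^m$, their probability converges to $m\prod\mu(\mathbf b)$. The limit therefore has a single spine of independent blobs with law $k\mu$, with independent finite branches on the other legs.

Its tree of blobs is a generic tree in the sense of [1]. By [1, Section 3 and Appendix B], the number of nodes within $R$ generations has mean $O(R^2)$, and is less than $\lambda R^2$ with probability at most $e^{-c/\sqrt\lambda}$ for small $\lambda$. By Borel–Cantelli it is almost surely $R^{2+o(1)}$, and all these blobs have size $O(\log R)$. So the ball $B_R$ has $R^{2+o(1)}$ vertices.

Let $V_R$ be the total size of the first $R$ spine blobs and their finite branches. It is a sum of $R$ independent variables with tail $O(y^{-1/2})$, so $V_R\le R^{2+o(1)}$ almost surely.

For $x\le1/2$, put $Q(x)=\sum_n(1-x)^np_n(r,r)$. The Dirichlet principle gives
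$$\frac1{Q(x)}=\min_{u(r)=1}\Big\{(1-x)\sum_{\rm edges}(\nabla u)^2+x\sum_v\deg(v)\,u(v)^2\Big\}.$$
Letting $u$ drop by $1/R$ across each of the first $R$ spine bridges bounds this by $1/R+Cx(1+V_R)$. On the other hand, any $u$ either falls below $1/2$ in $B_R$ or stays above it there. This gives the lower bound $\frac18\min(1/R,\,x|B_R|)$.

Taking $R\approx x^{-1/3}$ yields $Q(x)=x^{-1/3+o(1)}$. Since $p_{2n}(r,r)$ is decreasing and $p_{2n+1}(r,r)\le p_{2n}(r,r)$, we conclude that $p_{2n}(r,r)=n^{-2/3+o(1)}$. ∎

## 7 Discussion

The surfaces studied here have linearly many loops, but at $c=2$ the loops stay inside small blobs and do not affect the spectral dimension. The argument is by contradiction and gives no useful estimate of the size of the blobs. For the bridgeless ensemble it proves that the susceptibility diverges, but does not identify the exponent.

Two features of the model are essential to the proof. The first power of the determinant is exactly the Jacobian in Lemma 1, and exponentially distributed resistances make the evolution self-adjoint. We have not treated equal resistances, or $1<D<2$. For integer $D>2$, the extra coordinates preserve positivity and should only add gapless modes. One would, however, have to control their zero modes in Lemmas 3 and 9, and we have not done so.

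## Appendix

We prove Lemma 4. Let $\mu$ be the finite measure on pairs $(a,z)$ obtained from $\psi^2da$ by choosing a face $z$ of $a$. Follow the first process, and kill it when $z$ disappears. This gives a symmetric sub-Markov semigroup $e^{-tA}$ on $L^2(\mu)$, with $\rho(t)=\langle1,e^{-tA}1\rangle$. In particular $\rho$ is convex and decreasing. Tildes refer to the second process, so $A\le C\tilde A$ as forms.

For $j\ge0$, put $t_j=4^{-j}T_0$, $u_j=(1+t_jA)^{-1}1$ and $\mathcal P_j=\{u_j\ge1/2\}$. Then
$$\mu(\mathcal P_j)\le4\|u_j\|^2=4t_j^{-2}\int_0^\infty se^{-s/t_j}\rho(s)\,ds\le C4^jM .$$
Since $u_j$ is a positive solution of $(1+t_jA)u_j=1$, the ground state inequality gives $\|v\|^2+t_j\langle v,Av\rangle\ge\int v^2/u_j\,d\mu$. As $u_j\le1$, this implies
$$\int_{\mathcal P_j^c}v^2\,d\mu\le t_j\langle v,Av\rangle .$$
For $v_s=e^{-s\tilde A}1$ and $s\le T_0$, convexity gives
$$\langle v_s,\tilde Av_s\rangle=-\tilde\rho\,'(2s)\le\tilde\rho(s)/s\le MT_0/s^2 .$$

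Extend the second process to negative times, and let $s=2^{-j}T_0$. The mean number of persistent faces born during $[-s,0]$ is $\tilde\rho(T)-\tilde\rho(T+s)\le C2^{-j}M$. By reversibility, the mean number of older persistent faces that lie outside $\mathcal P_j$ at time $0$ is
$$\int_{\mathcal P_j^c}v_sv_T\,d\mu\le C\,t_j\,\frac{MT_0}{sT}\le C2^{-j}M .$$
So the mean number of persistent faces outside $\mathcal P_j$ is at most $C2^{-j}M$.

Let $j(z)$ be the first index with $(a,z)\in\mathcal P_j$. It is finite almost everywhere, and we set it to $0$ at the ends of the string. Define the code by including each $z$ independently with probability $\frac12\varepsilon\,8^{-j(z)}$. Then
$$-\log p(S|a)\le|S|\log(2/\varepsilon)+(\log8)\sum_{z\in S}j(z)+\varepsilon\sum_z8^{-j(z)} .$$
The last term has mean at most $C\varepsilon M$. For any integer $j_0\ge0$, the middle sum has mean at most $j_0\,\mathbb E|S|+C2^{-j_0}M$. Take $j_0=\lceil\log_2(1/\varepsilon)\rceil$. The same bound holds at the final time by reversibility. ∎

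## References

1. B. Durhuus, T. Jonsson and J. F. Wheater, *The spectral dimension of generic trees*, arXiv:math-ph/0607020.
2. E. Gwynne and J. Miller, *Random walk on random planar maps: spectral dimension, resistance and displacement*, Ann. Probab. 49 (2021).
3. J. Ambjørn, B. Durhuus and J. Fröhlich, Nucl. Phys. B257 (1985) 433; F. David, Nucl. Phys. B257 (1985) 543; V. Kazakov, I. Kostov and A. Migdal, Phys. Lett. B157 (1985) 295.
4. V. Knizhnik, A. Polyakov and A. Zamolodchikov, Mod. Phys. Lett. A3 (1988) 819.
5. J. Ambjørn, B. Durhuus and T. Jonsson, *Quantum Geometry*, Cambridge University Press, 1997.
6. E. Gwynne, N. Holden, J. Pfeffer and G. Remy, *Liouville quantum gravity with matter central charge in (1,25): a probabilistic approach*, arXiv:1903.09111.
7. V. Kazakov and A. Migdal, Nucl. Phys. B311 (1988) 171.
8. S. Dalley and I. Klebanov, *Light-cone quantization of the c=2 matrix model*, Phys. Lett. B298 (1993) 79.
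9. B. Durhuus, J. Fröhlich and T. Jonsson, Nucl. Phys. B240 (1984) 453.
10. Y. Feng, *Triviality of critical Fortuin–Kasteleyn decorated planar maps for q>4*, preprint, 2023; OpenAI, *Brownian continuum random tree limits of finite Fortuin–Kasteleyn maps above four*, preprint, 2026.
11. D. Kutasov and N. Seiberg, Nucl. Phys. B358 (1991) 600.
12. S. Weinberg, Phys. Rev. 150 (1966) 1313; C. B. Thorn, Phys. Rev. D17 (1978) 1073.
13. S. Mandelstam, Nucl. Phys. B64 (1973) 205.
14. R. Brooks, C. Smith, A. Stone and W. Tutte, Duke Math. J. 7 (1940) 312.
15. A. Abrams and R. Kenyon, *Fixed-energy harmonic functions*, Discrete Analysis (2017).
16. P. Flajolet and R. Sedgewick, *Analytic Combinatorics*, Cambridge University Press, 2009.
17. N. Broutin and J.-F. Marckert, *Asymptotics of trees with a prescribed degree sequence and applications*, arXiv:1110.5203.
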